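# A Kato–Rosenblum theorem for free operators: irreducible operators are not dense in the trace norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every trace-class perturbation of Voiculescu's circular operator is reducible. This answers in the negative the trace-norm density problem for irreducible operators, which grew out of Halmos's work of 1968, and disproves a conjecture of Fang, Jiang, Ma, Shen, Shi and Wang. The reason is a Kato–Rosenblum theorem for noncommuting operators: a freely independent tuple with bounded spectral densities is a direct summand of each of its trace-class perturbations. For self-adjoint pairs we show that boundedness of the densities is necessary. The same method proves that the free Hilbert transforms of Mei and Ricard are of weak type $(1,1)$.

## 1. Introduction

### The density problem

An operator on a separable complex Hilbert space is *irreducible* if it commutes with no nontrivial orthogonal projection. Irreducible operators are abundant in several senses. They form a norm-dense $G_\delta$ set (Halmos [H]). Every operator is a sum of two of them (Radjavi [Rad]). Every nonzero operator is a product of two of them, and this holds relative to any separable factor (Ma, Shen, Shi and Wang [MSSW]).

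Douglas observed, in [H], that Halmos's approximation can be made in Hilbert–Schmidt norm. Herrero [He, Lemma 4.33] proved it for every Schatten $p$-norm with $p>1$. These proofs use the Weyl–von Neumann–Kuroda theorem, which fails for the trace class. The remaining case is a long-standing problem [FJMSSW, Problem A].

> **Problem.** Given an operator $T$ and $\varepsilon>0$, is there a trace-class $K$ with $\|K\|_1<\varepsilon$ such that $T+K$ is irreducible?

The best previous results are due to Fang, Jiang, Ma, Shen, Shi and Wang [FJMSSW]. They give a positive answer for many classes, including operators for which $W^*(T)$ is of finite type I, or of type II$_1$ with nontrivial center. They prove that a positive answer in general is equivalent to the following conjecture of theirs: every generator of a II$_1$ factor has arbitrarily small trace-class perturbations that are direct sums of irreducible operators.

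We show that the answer is negative, even with no restriction on $\|K\|_1$. For operators with free, non-atomic real and imaginary parts we obtain an exact criterion.

**Theorem A.** *Let $a,b$ be freely independent self-adjoint elements with non-atomic distributions that generate a tracial von Neumann algebra $(M,\tau)$. Let $T=a+ib$ act on $L^2(M)$.*

1. *If both distributions have bounded densities, then for every trace-class $K$ the operator $T+K$ has a direct summand unitarily equivalent to $T$. In particular, $T+K$ is neither irreducible nor a direct sum of irreducible operators.*
2. *Otherwise, $T+K$ is irreducible for all $K$ in a dense $G_\delta$ subset of the trace class.*

For an explicit counterexample, let $\ell_1,\ell_2$ be the left creation operators on the full Fock space over $\mathbb C^2$. The operators $s_j=\ell_j+\ell_j^*$ are free and semicircular [VDN]. Hence **no trace-class perturbation of the circular operator $s_1+is_2$ is irreducible.**

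### The free Kato–Rosenblum theorem

Kato [K] and Rosenblum [Ro] proved that the absolutely continuous part of a self-adjoint operator survives trace-class perturbation. There are extensions to commuting tuples (Voiculescu [V1]) and to a single self-adjoint operator in a semifinite algebra (Li, Shen, Shi and Wang [LSSW]). Theorem A(1) follows from a version for free tuples. Densities are taken with respect to Lebesgue measure on $\mathbb R$ or $\mathbb T$.

**Theorem B.** *Let $(M,\tau)$ be generated by $*$-free elements $x_1,\dots,x_d$, where $2\le d<\infty$. Assume that each $x_i$ is self-adjoint or unitary and has a bounded density. Let $M$ act normally and unitally on a separable Hilbert space $\mathcal H$. Let $x_i'\in B(\mathcal H)$ be self-adjoint or unitary according as $x_i$ is, with $x_i'-x_i$ of trace class. Then there is an isometry $U$ on $\mathcal H$ such that*
$$x_i'U=Ux_i\qquad(1\le i\le d).$$

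No freeness or other relation is assumed for the $x_i'$. For example, a unitary representation of the free group $\mathbb F_d$ that agrees with the regular representation modulo the trace class contains the regular representation.

Two features differ from the classical theorem. First, absolute continuity is not enough, by Theorem A(2). Second, multiplicity can increase. If $P$ is the vacuum projection on the Fock space, the pair $((1-P)s_j(1-P))_{j=1,2}$ is the direct sum of a one-dimensional pair and two copies of $(s_1,s_2)$.

### Free Hilbert transforms

Consider either of the following settings.

* $N=\ast_i N_i$ is a tracial free product, and $L_i$ projects $L^2(N)$ onto the closed span of the reduced words beginning in $N_i$.
* $N$ is the von Neumann algebra of a free group, $i$ runs over the generators and their inverses, and $L_i$ projects onto the closed span of the reduced words beginning with $i$.

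For signs $\varepsilon_i=\pm1$, the *free Hilbert transform* is $H_\varepsilon=\sum_i\varepsilon_iL_i$. Mei and Ricard [MR] proved that it is completely bounded on $L^p$ for $1<p<\infty$. Their bound as $p\to\infty$ is $O(p^\gamma)$ with $\gamma=\log_2(1+\sqrt2)$. They also treat amalgamated free products, which we do not.

Weak type $(1,1)$ is known for the Hilbert transforms of subdiagonal algebras (Randrianantoanina [Ran]), but those are different operators. To our knowledge it was not known for $H_\varepsilon$.

**Theorem C.** *Let $H_\varepsilon$ act entrywise on $M_n(L^2(N))$. For all $n$, all $y\in M_n(L^2(N))$ and all $s>0$,*
$$(\mathrm{Tr}\otimes\tau)\big(1_{(s,\infty)}(|H_\varepsilon y|)\big)\le \frac{208}{s}\,\|y\|_{L^1}.$$
*Consequently the completely bounded norm of $H_\varepsilon$ on $L^p(N)$ is at most $Cp^2/(p-1)$, with $C$ universal.*

The classical Hilbert transform shows that this order of growth is optimal.

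### Method

For a dense set of finite-rank perturbations, we find an isometric intertwiner by solving a linear system over $M$ with more unknowns than equations. The main difficulty is that these isometries might tend weakly to zero as the perturbations converge. We control them by an exact identity, the *sum rule* (3.2), whose coefficients are continuous in the trace norm. Applied to a suitable reflection, the same identity gives Theorem C.

The operators $D_j$ below are a dual system in the sense of Voiculescu [V2], up to normalization. The algebra $\mathcal E$ is his commutant modulo the trace class [V3]. The form of the intertwiner is modelled on Friedrichs's stationary method [F]. The functional $\chi$ was suggested by the count of vertices minus edges in Connes's trace formula for free groups [C, IV.5].

## 2. Preliminaries

In Sections 2 and 3,
$$M=A_0*A_1*\dots*A_d,\qquad d\ge1,$$
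is a tracial free product. For $j\ge 1$, $A_j=W^*(x_j)$, where $x_j$ is self-adjoint or unitary and has a bounded density. The algebra $A_0$ is arbitrary; it will be $\mathbb C$ in Sections 4 and 5. Let $\mathcal A$ be the $*$-algebra generated by $A_0$ and the $x_j$. A *reduced word* is a nonempty product of trace-zero elements of the $A_j$ in which neighbouring letters come from different algebras.

### Notation

Put $H=L^2(M)$ and regard its elements as operators affiliated with $M$. Let $P$ be the projection onto $\mathbb C1$. We write $\theta_{\xi,\eta}\zeta=\langle\zeta,\eta\rangle\xi$.

Elements of $H^k$ are *rows*, and $\Omega_1,\dots,\Omega_k$ are the rows of the identity matrix $1_k$. An operator on $H$ also acts coordinatewise on $H^k$, under the same name. Thus $M$ acts on the left, and $P=\sum_j\theta_{\Omega_j,\Omega_j}$ on $H^k$.

For a rectangular matrix $y$ over $M$, put $\rho(y)\xi=\xi y$. The commutant of $M$ on $H^k$ is $\rho(M_k(M))$. We write $\tau$ also for the *unnormalized* trace $\mathrm{Tr}\otimes\tau$ on matrices. For $y\in M_k(M)$ and a projection $q\in M_k(M)$,
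$$\langle\xi y,\eta\rangle=\tau(\eta^*\xi y),\qquad \mathrm{Tr}(P\rho(y))=\tau(y),\qquad \dim_M(H^kq)=\tau(q).$$
The norm $\|\cdot\|_1$ is the trace norm of Hilbert space operators, while $\|\cdot\|_{L^p}$ refers to $\tau$.

A *perturbation* of $x=(x_i)$ is a tuple $x_i'=x_i+K_i$ in which $K_i$ is of trace class and $x_i'$ is self-adjoint or unitary according as $x_i$ is. An operator that intertwines two such tuples also intertwines their adjoints. Hence its polar part is again an intertwiner.

### Dual operators

There is a bounded operator $C_j$ on $L^2(A_j)=L^2(\mu_j)$ with $[C_j,x_j]=P$ on that space. One choice is
$$(C_jf)(s)=\mathrm{p.v.}\int\frac{f(t)}{t-s}\,d\mu_j(t).$$
It is bounded because the Hilbert transform is bounded on $L^2$ of Lebesgue measure and $\mu_j$ has a bounded density. Any other choice will do equally well.

Let $F_j$ be the closed span of $1$ and the reduced words that do not end in $A_j$. Let $F_j'$ be the closed span of $1$ and those that do not begin in $A_j$. Multiplication gives unitary identifications
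$$H=F_j\otimes L^2(A_j),\qquad H=L^2(A_j)\otimes F_j'.$$
Define $D_j=1\otimes C_j$ using the first, and $Y_j=C_j\otimes1$ using the second.

**Lemma 2.1.** *The operator $D_j$ commutes with $A_0$, and $Y_j$ commutes with $\rho(A_0)$. For $1\le i,j\le d$,*
$$[D_j,x_i]=\delta_{ij}P=[Y_j,\rho(x_i)],\qquad [Y_i,D_j]=0,\qquad [Y_j,P]=[D_j,P].\tag{2.1}$$

*Proof.* For $i\ne j$, including $i=0$, left multiplication by $A_i$ preserves $F_j$. It therefore acts on the first factor of $F_j\otimes L^2(A_j)$ and commutes with $D_j$.

Left multiplication by $A_j$ preserves $F_j\ominus\mathbb C1$. So $x_j$ commutes with $D_j$ on $(F_j\ominus\mathbb C1)\otimes L^2(A_j)$. On the remaining summand $L^2(A_j)$ the commutator is $[C_j,x_j]=P$. The assertions about $Y_j$ and right multiplications follow symmetrically.

Let $F_{ij}$ be the closed span of the reduced words that neither begin in $A_i$ nor end in $A_j$. If $i\neq j$, then
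$$H=L^2(A_i)\otimes(\mathbb C1\oplus F_{ij})\otimes L^2(A_j).$$
Here $Y_i$ acts on the first factor and $D_j$ on the last, so they commute. If $i=j$, then
$$H=L^2(A_j)\oplus\big(L^2(A_j)\otimes F_{jj}\otimes L^2(A_j)\big).$$
On the second summand $Y_j$ and $D_j$ act on different factors. On the first, which contains $1$, both equal $C_j$. This gives the last two identities. ∎

We shall use the following elementary lemma twice.

**Lemma 2.2.** *Let $X\in M_{r,k}(L^2(M))$. Suppose that $\tau(p)\le\varepsilon+\|Xp\|_{L^2}^2$ for every projection $p\in M_k(M)$. Then there is $w\in M_{k,r}(M)$ with $\|w\|\le\sqrt2$ such that $Xw$ is a projection of trace at least $k-2\varepsilon$.*

*Proof.* Let $X=v|X|$ be the polar decomposition and put $p=1_{[0,1/2]}(|X|^2)$. Then $\tau(p)\le\varepsilon+\tau(p)/2$, so $\tau(p)\le2\varepsilon$. Let $g(t)=1/t$ for $t^2>1/2$ and $g(t)=0$ otherwise. With $w=g(|X|)v^*$ we get $Xw=v(1-p)v^*$, a projection equivalent to $1-p$. ∎

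## 3. The sum rule

Fix a finite $k$. Let $\mathcal E$ be the $*$-algebra of all $Z\in B(H^k)$ that commute with $A_0$ and have trace-class commutators with $x_1,\dots,x_d$. Define
$$\chi(Z)=\mathrm{Tr}(PZ)+\sum_{i=1}^d\mathrm{Tr}\big(Y_i[Z,x_i]\big),\qquad Z\in\mathcal E.$$
Note that $\chi(\rho(y))=\tau(y)$ for $y\in M_k(M)$. Put
$$\mathcal C=\{S\in\mathcal E:\ \chi(SZ)=\chi(ZS)\text{ for all }Z\in\mathcal E\}.$$
This is a unital algebra. If $S\in\mathcal C$ is invertible in $\mathcal E$, then $S^{-1}\in\mathcal C$.

**Lemma 3.1.** *The algebra $\mathcal C$ contains $D_1,\dots,D_d$ and $\rho(M_k(M))$.*

*Proof.* Let $S,Z\in\mathcal E$. The Jacobi identity and cyclicity of the trace give
$$\chi([S,Z])=\mathrm{Tr}([P,S]Z)+\sum_i\mathrm{Tr}\big([Y_i,[S,x_i]]Z\big)+\sum_i\mathrm{Tr}\big([Y_i,S][Z,x_i]\big).\tag{3.1}$$
Cyclicity is legitimate because every product contains one of the trace-class factors $P$, $[S,x_i]$, $[Z,x_i]$. Since $\tau$ is a trace, we also have $[P,\rho(y)]=[P,y]$ for $y\in M$. Now evaluate (3.1) using Lemma 2.1.

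* For $S=D_j$, it equals $\mathrm{Tr}\big(([P,D_j]+[Y_j,P])Z\big)=0$.
* For $S=\rho(x_j)$, it equals $\mathrm{Tr}([P,x_j]Z)+\mathrm{Tr}(P[Z,x_j])=0$.
* For $S=\rho(y)$ with $y\in A_0$, it equals $\mathrm{Tr}([P,y]Z)=\mathrm{Tr}(P[y,Z])=0$.
* For $S=\rho(y)$ with $y\in M_k(\mathbb C)$, every term vanishes.

Thus $\mathcal C$ contains the $D_j$ and $\rho(M_k(\mathcal A))$.

For $y\in M_k(M)$ we have $[\rho(y)Z,x_i]=\rho(y)[Z,x_i]$ and $[Z\rho(y),x_i]=[Z,x_i]\rho(y)$. So $\chi(\rho(y)Z)$ and $\chi(Z\rho(y))$ are normal functionals of $y$. They agree on $M_k(\mathcal A)$, hence on $M_k(M)$. ∎

Call a perturbation on $H^k$ *elementary* if each $K_i$ has finite rank and its range consists of rows with entries in $M$.

**Proposition 3.2.** *Let $x_i'=x_i+K_i$ be an elementary perturbation on $H^k$, and put*
$$\Theta=P+\sum_i[Y_i,K_i].$$
*There is a coisometry $V$ on $H^k$ that commutes with $A_0$, satisfies $Vx_i'=x_iV$ for all $i$, and obeys*
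$$\mathrm{Tr}\big(\Theta\,V^*\rho(y)V\big)=\tau(y)\qquad(y\in M_k(M)).\tag{3.2}$$
*Equivalently, if $\Theta=\sum_l\theta_{\eta_l,\zeta_l}$ is written as a finite sum, then*
$$\sum_l(V\zeta_l)^*(V\eta_l)=1_k\quad\text{in }L^1(M_k(M)).\tag{3.3}$$

*Proof.* **An intertwiner.** Write
$$K_i=\sum_{\nu:\,i(\nu)=i}\theta_{\xi_\nu,\eta_\nu},$$
where $\nu$ runs over $\{1,\dots,m\}$, $\xi_\nu\in M_{1,k}(M)$ and $\eta_\nu\in H^k$. For $v_0\in M_k(M)$ and rows $v_1,\dots,v_m\in M_{1,k}(M)$, set
$$W=\rho(v_0^*)+\sum_\nu\rho(\xi_\nu)\,D_{i(\nu)}\,\rho(v_\nu^*).$$
Padding the rows with zeros to make square matrices, we see from Lemma 3.1 that $W\in\mathcal C$. By (2.1),
$$[W,x_i]=\sum_{i(\nu)=i}\theta_{\xi_\nu,v_\nu},\qquad\text{while}\qquad K_iW=\sum_{i(\nu)=i}\theta_{\xi_\nu,W^*\eta_\nu}.$$
Hence $Wx_i=x_i'W$ for all $i$, provided that $W^*\eta_\nu=v_\nu$ for all $\nu$. Written out, these conditions are
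$$\eta_\nu v_0+\sum_{\mu=1}^m\Big(D_{i(\mu)}^*(\eta_\nu\xi_\mu^*)-\delta_{\nu\mu}1\Big)v_\mu=0\qquad(1\le\nu\le m).$$
This is a system $Gv=0$. Here $G\in M_{m,k+m}(L^2(M))$ is given, and $v\in M_{k+m,k}(M)$ is obtained by stacking $v_0,\dots,v_m$.

The right support $s$ of $G$ is equivalent to its left support, which lies under $1_m$. So $1_{k+m}-s$ has unnormalized center-valued trace at least $k$. By comparison of projections, there is $v$ with $v^*v=1_k$ and $vv^*\le 1_{k+m}-s$. Then $Gv=0$. Fix this $v$ and the corresponding $W$.

**Injectivity.** The operator $W^*W$ commutes with $M$. So $W^*W=\rho(h)$ for some $h\ge0$, and the projection onto $\ker W$ is $\rho(p)$ for a projection $p\in M_k(M)$.

We have $\rho(p)W^*=0$. Applying this to $\eta_\nu$ gives $v_\nu p=0$ for $\nu\ge1$. The formula for $W$ then gives $0=\rho(p)W^*=\rho(v_0p)$. Thus $vp=0$, and $p=v^*vp=0$.

The polar part $U$ of $W$ is therefore an isometry. It commutes with $A_0$ and satisfies $Ux_i=x_i'U$. Put $V=U^*$.

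**The identity.** If $Z$ commutes with $A_0$ and with every $x_i'$, then $[Z,x_i]=[K_i,Z]$. Consequently
$$\chi(Z)=\mathrm{Tr}(\Theta Z).$$
Let $e_t=1_{[t,\infty)}(h)$ and $U_t=U\rho(e_t)$ for $t>0$. Then $U_t$ is $W$ times an element of $\rho(M_k(M))$, so $U_t\in\mathcal C$. Hence
$$\mathrm{Tr}\big(\Theta U_t\rho(y)U_t^*\big)=\chi\big(U_t\rho(y)U_t^*\big)=\chi\big(\rho(y)U_t^*U_t\big)=\tau(e_ty).$$
As $t\downarrow0$ we have $e_t\uparrow1_k$, and (3.2) follows. Finally, (3.3) is a restatement of (3.2), because
$$\mathrm{Tr}\big(\theta_{\eta,\zeta}V^*\rho(y)V\big)=\tau\big((V\zeta)^*(V\eta)y\big).\qquad∎$$

## 4. Proof of Theorem B

Now $A_0=\mathbb C$ and $d\ge2$. Each $A_j$ is a separable diffuse abelian algebra, so $M\cong L(\mathbb F_d)$ is a II$_1$ factor. Its separable normal modules are classified by their dimension in $[0,\infty]$.

### Reduction

Given $x'$ on $\mathcal H$, let $\mathcal H_{\rm reg}$ be the closed span of the ranges of all bounded $W:H\to\mathcal H$ with $Wx_i=x_i'W$ for all $i$.

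Take a maximal orthogonal family of nonzero reducing subspaces on each of which $x'$ is unitarily equivalent to the restriction of $x$ to a submodule of $H$. By polar decomposition and maximality, every such $W$ has range in their sum. So this sum is $\mathcal H_{\rm reg}$. In particular, $\mathcal H_{\rm reg}$ is a normal $M$-module in which $x_i$ acts as $x_i'$. Put
$$m(x')=\dim_M\mathcal H_{\rm reg}.$$
This number is additive under direct sums. Again by polar decomposition, if $S:\mathcal H\to H^r$ is bounded and $Sx_i'=x_iS$ for all $i$, where $r\le\infty$, then
$$m(x')\ge\dim_M\overline{\operatorname{ran}S}.\tag{4.1}$$

It suffices to prove $m(x')\ge\dim_M\mathcal H$. If $\dim_M\mathcal H<\infty$, add a module so that the sum is $H^k$ with $k$ finite, and extend the $K_i$ by zero. By additivity, we may therefore assume that $\mathcal H=H^k$ with $k\le\infty$.

Choose finite-rank projections $Q_n\uparrow1$ whose ranges consist of finitely supported rows with entries in $M$.

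* If $x_i$ is self-adjoint, put $x_i^{(n)}=x_i+Q_nK_iQ_n$.
* If $x_i$ is unitary, write $x_i'=x_i\exp(\Lambda_i)$ with $\Lambda_i$ skew-adjoint and of trace class, and put $x_i^{(n)}=x_i\exp(Q_n\Lambda_iQ_n)$.

In both cases $K_i^{(n)}=x_i^{(n)}-x_i$ tends to $K_i$ in trace norm. Each $x^{(n)}$ is an elementary perturbation on finitely many coordinates and equals $x$ on the others.

### Finite $k$

Let $V_n$ and $\Theta_n$ be given by Proposition 3.2 for $x^{(n)}$. Since the $Y_i$ are bounded, $\Theta_n$ converges in trace norm to $\Theta=P+\sum_i[Y_i,K_i]$.

Fix $\varepsilon>0$. Approximate the positive part of $\operatorname{Re}\Theta$ in trace norm by a positive finite-rank operator. This gives vectors $\zeta_1,\dots,\zeta_r$, independent of $n$, such that for all large $n$,
$$\operatorname{Re}\mathrm{Tr}(\Theta_nZ)\le\varepsilon+\sum_{l=1}^r\langle Z\zeta_l,\zeta_l\rangle\qquad(0\le Z\le1).$$
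Let $X_n$ be the matrix with rows $V_n\zeta_1,\dots,V_n\zeta_r$. For a projection $p\in M_k(M)$, take $Z=V_n^*\rho(p)V_n$. The sum rule gives
$$\tau(p)\le\varepsilon+\|X_np\|_{L^2}^2.$$
By Lemma 2.2 there is $w_n$ with $\|w_n\|\le\sqrt2$ such that $e_n=X_nw_n\in M_r(M)$ is a projection of trace at least $k-2\varepsilon$.

Put $S_n=\rho(w_n)V_n:H^k\to H^r$. Then $\|S_n\|\le\sqrt2$ and $S_nx_i^{(n)}=x_iS_n$. The rows of $e_n$ are the vectors $S_n\zeta_l$.

Pass to a subsequence along which $S_n\to S$ and $e_n\to e$ in the weak operator topology. Since $x_i^{(n)}\to x_i'$ in norm, $Sx_i'=x_iS$. Moreover $0\le e\le1$, $\tau(e)\ge k-2\varepsilon$, and the rows of $e$ are the vectors $S\zeta_l$.

The submodule $\overline{\operatorname{ran}S}$ thus contains $\overline{H^re}$, which has dimension $\tau(\operatorname{supp}e)\ge\tau(e)$. By (4.1), $m(x')\ge k-2\varepsilon$. Since $\varepsilon$ is arbitrary, $m(x')\ge k$.

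### Infinite $k$

Suppose that the $K_i^{(n)}$ are supported on $H^{k_n}$, and apply Proposition 3.2 there. Let $X_n$ be the square matrix with rows $V_n\Omega_j$, $j\le k_n$. The contribution of $P$ to (3.2) is $\tau(X_n^*X_ny)$. Therefore
$$\|X_n^*X_n-1\|_{L^1}\le\Big\|\sum_i[Y_i,K_i^{(n)}]\Big\|_1\le c,$$
with $c$ independent of $n$.

Write $X_n=w_n|X_n|$ with $w_n$ unitary. Since $(t-1)^2\le|t^2-1|$ for $t\ge0$,
$$\|X_nw_n^*-1\|_{L^2}^2=\big\||X_n|-1\big\|_{L^2}^2\le c.$$
Let $S_n$ be $\rho(w_n^*)V_n$ on $H^{k_n}$ and the identity on the other coordinates. It is a contraction with $S_nx_i^{(n)}=x_iS_n$ and
$$\sum_{j=1}^\infty\|S_n\Omega_j-\Omega_j\|^2\le c.$$
A weak limit point $S$ satisfies the same inequality, and $Sx_i'=x_iS$. The orthogonal complement of its range has $M$-dimension
$$\sum_j\operatorname{dist}(\Omega_j,\operatorname{ran}S)^2\le c.$$
So $\overline{\operatorname{ran}S}$ has infinite dimension, and $m(x')=\infty$ by (4.1). This proves Theorem B. ∎

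## 5. Proof of Theorem A

### Part (1)

Apply Theorem B to $a+\operatorname{Re}K$ and $b+\operatorname{Im}K$. The range of $U$ reduces $T+K$, and the restriction is unitarily equivalent to $T$.

The corner of $W^*(T+K)'$ cut out by $UU^*$ is isomorphic to the II$_1$ factor $M'$. On the other hand, if an operator $S$ is irreducible or a direct sum of irreducible operators, the identity of $W^*(S)'$ is a sum of minimal projections. Such an algebra is of type I and has no II$_1$ corner. This proves (1).

### Part (2)

By symmetry, assume that the distribution $\mu$ of $a$ has no bounded density. Then there are intervals $I$ with $\mu(I)>0$ and $|I|/\mu(I)$ arbitrarily small. Let $\mathcal X$ be the space of perturbations $(a',b')$ of $(a,b)$, which is complete in the trace-norm metric.

**Claim.** *Let $\eta\in H$ and $\varepsilon>0$. For a dense set of pairs in $\mathcal X$, there are finitely many orthonormal eigenvectors of the first operator such that $\eta$ is at distance less than $\varepsilon$ from the reducing subspace of the pair that they generate.*

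*Proof.* Let $H_n$ be the closed span of $1$ and the reduced words of length at most $n$. It suffices to approximate pairs $a'=a+K_1$, $b'=b+K_2$ in which $K_1,K_2$ have finite rank and range in some $H_n$.

Let $G$ be the closed span of the reduced words of length greater than $n$ that begin in $W^*(a)$. Put $\mathcal L=\overline{W^*(b)G}$. Then
$$H_{n+1}^\perp\subset \mathcal L\subset H_n^\perp.$$
So $\mathcal L$ reduces $b'$, and $b'=b$ on $\mathcal L$. Let $E$ be the reducing subspace of $(a',b')$ generated by $G$. It contains $\mathcal L$, so $E^\perp\subset H_{n+1}$.

*The space $E^\perp$ is finite-dimensional.* Let $F$ be the span of the spaces $w(a,b)\operatorname{ran}K_j$, where $j=1,2$ and $w$ runs over monomials of degree at most $n+1$. If $\zeta\in E^\perp\cap F^\perp$, then
$$w(a,b)\zeta=w(a',b')\zeta\in H_{n+1}$$
for all monomials of degree at most $n+2$. But for any vector in $H_l\setminus H_{l-1}$, with $H_{-1}=0$, one of $a,b$ maps it into $H_{l+1}\setminus H_l$. This is seen from its component of top length. Hence $\zeta=0$, and $\dim E^\perp\le\dim F<\infty$.

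In particular, $E^\perp$ has an orthonormal basis of eigenvectors of $a'$. Choose $\eta_0\in E^\perp$, orthonormal vectors $\zeta_1,\dots,\zeta_m\in G$, and polynomials $p_l$ with
$$\Big\|\eta-\eta_0-\sum_{l=1}^mp_l(a',b')\zeta_l\Big\|<\varepsilon.\tag{5.1}$$

*Creating eigenvectors.* Since $b$ has no atoms, $W^*(b)$ contains a Haar unitary $v$. Let $R\ge1$ and let $I$ be an interval with $t=\mu(I)>0$. Put
$$q=1_I(a),\qquad\lambda=\tau(aq)/t,\qquad J=\lceil R/t\rceil,$$
$$\xi_{jl}=t^{-1/2}\,q\,v^j\zeta_l\qquad(1\le j\le J,\ 1\le l\le m).$$
The subspaces $L^2(W^*(a))\otimes v^j\zeta_l$ are mutually orthogonal and lie in $H_{n+1}^\perp$. Each reduces $a'$, which equals $a$ there. The vector $\xi_{jl}$ is a unit vector in the corresponding subspace. The vector $r_{jl}=(a-\lambda)\xi_{jl}$ is orthogonal to it and has norm at most $|I|$. Define
$$a''=a'-\sum_{j,l}\big(\theta_{r_{jl},\xi_{jl}}+\theta_{\xi_{jl},r_{jl}}\big).$$
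Then $a''\xi_{jl}=\lambda\xi_{jl}$, $a''=a'$ on $E^\perp$, and
$$\|a''-a'\|_1\le2mJ|I|\le4mR\,\frac{|I|}{\mu(I)}.\tag{5.2}$$

Since $\xi_{jl}\in\mathcal L$, a subspace that reduces $b'$ and contains all the $\xi_{jl}$ also contains the vectors $v^{-j}\xi_{jl}$. It therefore contains
$$\zeta_l'=\frac1{Jt}\sum_{j=1}^Jv^{-j}qv^j\zeta_l=\zeta_l+\frac1{Jt}\sum_{j=1}^Jv^{-j}(q-t)v^j\zeta_l.$$
By freeness, the terms of the last sum are orthogonal and have squared norm $t(1-t)$. So $\|\zeta_l'-\zeta_l\|^2\le1/R$.

Choose $R$ large, and then choose $I$ so that (5.2) is as small as we please. Then (5.1) remains true with $a''$ and $\zeta_l'$ in place of $a'$ and $\zeta_l$. The pair $(a'',b')$ has the required property, with eigenvectors the $\xi_{jl}$ and the basis of $E^\perp$. ∎

We finish with a category argument in the spirit of [H]. For orthogonal unit vectors $\eta,\eta'$, let $\mathcal O(\eta,\eta',\varepsilon)$ be the set of pairs in $\mathcal X$ such that $|\langle Z\eta,\eta'\rangle|<2\varepsilon$ for every contraction $Z$ commuting with the pair. Its complement is closed, by weak compactness of the unit ball of $B(H)$.

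To see that it is dense, take a pair as in the Claim, with eigenvectors $e_1,\dots,e_r$. Make two arbitrarily small self-adjoint finite-rank changes.

* Add a real combination of the $\theta_{e_j,e_j}$ to the first operator so that each $e_j$ spans an eigenspace. This is possible because the point spectrum is countable.
* Change the second operator so that its matrix entries between $e_1$ and each other $e_j$ are nonzero.

If the changes are small enough, $\eta$ is still at distance less than $\varepsilon$ from the reducing subspace generated by the $e_j$, since this is witnessed by finitely many polynomials.

A contraction $Z$ commuting with the new pair is reduced by each line $\mathbb Ce_j$, and it acts on all these lines by the same scalar $c$. Hence $Z=c$ on the reducing subspace they generate, and $\|Z\eta-c\eta\|<2\varepsilon$. So the new pair lies in $\mathcal O(\eta,\eta',\varepsilon)$.

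Fix an orthonormal basis $(f_j)$ of $H$. Intersect the sets $\mathcal O(\eta,\eta',1/n)$ over all $n$ and all pairs $(\eta,\eta')$ of the form $(f_j,f_l)$ or $2^{-1/2}(f_j+f_l,\,f_j-f_l)$ with $j\ne l$. By Baire's theorem the intersection is a dense $G_\delta$, and every pair in it has scalar commutant. This proves Theorem A. ∎

## 6. Proof of Theorem C

For a matrix $y$ of affiliated operators put $d_s(y)=\tau(1_{(s,\infty)}(|y|))$, and call $d_0(y)$ its *rank*. We use the standard inequalities [FK]
$$d_{s+t}(y+z)\le d_s(y)+d_t(z),\qquad d_s(y)\le s^{-p}\|y\|_{L^p}^p,$$
and the fact that rank does not increase under multiplication.

Take $M=A_0*W^*(u)$ with $u=x_1$ a Haar unitary. In Section 2 choose $C_1u^m=u^{m-1}$ for $m\ge1$ and $C_1u^m=0$ for $m\le0$. Let $L$ and $R$ be the projections onto the closed spans of the reduced words that begin, respectively end, with a positive power of $u$. Then $D=D_1$ and $Y=Y_1$ are given by
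$$D(y)=R(y)u^*,\qquad Y(y)=u^*L(y).$$
In particular $D(\mathcal A)\subset\mathcal A$.

**Proposition 6.1.** *For $y\in M_n(L^2(M))$ and $s>0$, we have $d_s(Ry)\le52\|y\|_{L^1}/s$.*

*Proof.* It suffices to prove that
$$d_2(R(gf))\le26\delta\quad\text{whenever } f,g\in M_n(\mathcal A),\ \ \|f\|_{L^2}^2\le\delta,\ \ \|g\|_{L^2}^2\le\delta.\tag{6.1}$$
Indeed, polar decomposition gives $y=gf$ with $f,g\in L^4$ and $\|f\|_{L^2}^2=\|g\|_{L^2}^2=\|y\|_{L^1}$. Approximate $f$ and $g$ in $L^4$ by elements of $M_n(\mathcal A)$. The products converge to $y$ in $L^2$, and $d_2$ is lower semicontinuous on $L^2$. So $d_2(Ry)\le26\|y\|_{L^1}$, and scaling gives the proposition.

**Step 1: a reflection.** We work on $H^{2n}$, and apply operators on this space to matrices row by row. Let $\mathbb E$ denote entrywise application of the trace of $M$. Define
$$\varphi=(0,\ f^*),\qquad \xi=(1_n,\ f^*),\qquad \kappa=2\big(1+\mathbb E(f^*f)\big)^{-1}.$$
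Here $\varphi$ and $\xi$ are $n\times2n$ matrices, and $\kappa$ is a scalar matrix with $0<\kappa\le2$.

The map $\eta\mapsto\eta-\mathbb E(\eta\xi^*)\kappa\xi$ is the reflection that equals $-1$ on the span of the rows $\xi_i$ of $\xi$. Let $u'$ be $u$ times this reflection. It is an elementary perturbation of $u$, with
$$u'-u=-\sum_{i,j}\kappa_{ij}\theta_{u\xi_j,\xi_i},\qquad u'\xi=-u\xi.$$
Let $V$ be given by Proposition 3.2, and put $\alpha=V(1_{2n})$ and $\beta=V\xi$. Then $V(u\xi)=-Vu'\xi=-u\beta$. The sum rule (3.3) reads
$$\alpha^*\alpha-\beta^*\kappa\,V(Yu\xi)-(VY^*\xi)^*\kappa\,u\beta=1_{2n}.\tag{6.2}$$

Since $Y(u)=1$ and $Y^*(1)=u$, we have
$$Yu\xi=\xi+\varphi_1,\qquad Y^*\xi=u\xi+\varphi_2,$$
where $\varphi_1=(u^*Lu-1)\varphi$ and $\varphi_2=(L-1)u\varphi$. Both have $L^2$-norm at most $\sqrt\delta$. Put $\gamma=V\varphi_1+u^*V\varphi_2$, so that $\|\gamma\|_{L^2}^2\le4\delta$.

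On substitution into (6.2), the terms $\beta^*\kappa\beta$ cancel. Taking real parts gives
$$1_{2n}=\alpha^*\alpha-\operatorname{Re}(\beta^*\kappa\gamma)\le\alpha^*\alpha+\beta^*\beta+\gamma^*\gamma.\tag{6.3}$$

**Step 2: an approximate inverse.** For $z\in M_n(L^2(M))$ put $\Phi(z)=V(0,z)$, and let
$$X=\begin{pmatrix}\beta\\ \Phi(1_n)\end{pmatrix}=\alpha+\begin{pmatrix}V\varphi\\0\end{pmatrix}.$$
Then $\beta^*\beta\le X^*X$ and $\alpha^*\alpha\le2X^*X+2(V\varphi)^*(V\varphi)$. So (6.3) gives
$$1_{2n}\le3X^*X+h,\qquad h\ge0,\quad\tau(h)\le6\delta.$$
Apply Lemma 2.2 to $\sqrt3X$. We obtain $w$ with $\|w\|\le\sqrt6$ such that $q=Xw$ is a projection with $\tau(1_{2n}-q)\le12\delta$.

Write $q$ in $n\times n$ blocks, and let $w_1$ consist of the first $n$ columns of $w$. Then
$$\beta w_1=q_{11},\qquad\Phi(1_n)w_1=q_{21},\qquad d_0(1_n-q_{11})\le12\delta.\tag{6.4}$$

**Step 3: recovering $R$.** The map $\Phi$ commutes with left multiplication by $M_n(A_0)$. From $Vu'=uV$ we get
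$$\Phi(uz)=u\Phi(z)-\mathbb E(zf)\,u\kappa\beta.$$
For $z\in M_n(\mathcal A)$ put $\Delta(z)=D(zf)-zD(f)$. This map also commutes with $M_n(A_0)$, and (2.1) gives
$$\Delta(uz)=u\Delta(z)+\mathbb E(zf).$$
Thus the linear map $z\mapsto\Phi(z)-z\Phi(1_n)+\Delta(z)u\kappa\beta$ commutes with $u$ and with $M_n(A_0)$, and it vanishes at $1_n$. It therefore vanishes on $M_n(\mathcal A)$.

Take $z=g$ and multiply on the right by $w_1$. By (6.4),
$$\Delta(g)u\kappa\,q_{11}=gq_{21}-\Phi(g)w_1=:y_0,\qquad \|y_0\|_{L^2}^2\le(1+\sqrt6)^2\delta\le12\delta.$$
Hence $\Delta(g)u-y_0\kappa^{-1}$ has rank at most $12\delta$.

The scalar projection $r=1_{(1,\infty)}(\mathbb E(f^*f))$ has trace at most $\delta$, and $\|\kappa^{-1}(1-r)\|\le1$. Since $\Delta(g)u=R(gf)-gR(f)$, we arrive at
$$R(gf)=gR(f)+y_0\kappa^{-1}(1-r)+y_1,\qquad d_0(y_1)\le13\delta.$$
The first term has $L^1$-norm at most $\delta$. The second has squared $L^2$-norm at most $12\delta$. Therefore
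$$d_2(R(gf))\le\delta+12\delta+13\delta,$$
which is (6.1). ∎

**Proof of Theorem C.** For a set $S$ of indices, let $R_S$ project onto the closed span of the reduced words of $N$ whose last letter has index in $S$. We use a variant of an embedding trick from [MR]. Take $A_0=N$ and define a trace-preserving embedding $\pi:N\to N*W^*(u)$ as follows.

* For a free product, let $\pi(y)=u^*yu$ for $y\in N_i$ with $i\in S$, and $\pi(y)=y$ for $y\in N_i$ with $i\notin S$. This preserves the trace because $u^*Nu$ and $N$ are free.
* For a free group, let $\pi(t)=u^{-1_S(t^{-1})}\,t\,u^{1_S(t)}$ for each letter $t$. This defines a group homomorphism, which is injective because setting $u=1$ gives a left inverse.

In both cases the image of a reduced word ends in a positive power of $u$ exactly when its last index lies in $S$. So $R\pi=\pi R_S$, and $R_S$ satisfies the estimate of Proposition 6.1. Taking adjoints of elements shows that every projection $\sum_{i\in S}L_i$ satisfies it too. Since $H_\varepsilon$ is a difference of two such projections,
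$$d_s(H_\varepsilon y)\le2\cdot\frac{52}{s/2}\,\|y\|_{L^1}=\frac{208}{s}\,\|y\|_{L^1}.$$

For the $L^p$ bound, take $y\in M_n(N)$ and split it along the spectral projections of $|y|$ at level $s$. Since $H_\varepsilon$ is a contraction on $L^2$,
$$d_{2s}(H_\varepsilon y)\le\frac{208}s\,\tau\big(|y|1_{(s,\infty)}(|y|)\big)+\frac1{s^2}\,\tau\big(|y|^21_{[0,s]}(|y|)\big).$$
Integrating against $2^pp\,s^{p-1}ds$ gives, for $1<p<2$,
$$\|H_\varepsilon y\|_{L^p}^p\le2^pp\Big(\frac{208}{p-1}+\frac1{2-p}\Big)\|y\|_{L^p}^p.$$
This proves the bound for $1<p\le3/2$. Since $H_\varepsilon$ is self-adjoint on $L^2$, duality gives it for $p\ge3$. Complex interpolation covers the remaining range. All constants are independent of $n$. ∎
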